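\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}

\title[Skoda's estimate under a lower Ricci bound]{Skoda's estimate under a lower Ricci bound and non-collapsing of K\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the constants in Skoda's uniform integrability theorem on a compact K\"ahler manifold depend only on the dimension, a lower bound for the Ricci curvature and an upper bound for the diameter. No lower volume bound, polarization or control of the complex structure is needed. We also prove a scale-invariant version on geodesic balls. As a consequence, the $L^\infty$-estimate for Monge-Amp\`ere equations and the local non-collapsing estimate in big cohomology classes hold uniformly when the background ranges over all K\"ahler manifolds in Gromov's precompact class.
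\end{abstract}

\maketitle

\noindent {\bf Classification AMS 2020:} 32U05, 32W20, 32Q15, 53C23.

\section{Introduction}

Pluripotential theory has become an important source of compactness theorems in K\"ahler geometry. Guo-Phong-Song-Sturm \cite{GPSS} discovered that an entropy bound on the volume form of a K\"ahler metric controls its diameter and the volume of its balls. Their results were refined and extended to singular metrics in \cite{GT,Vu,NV}, and optimal exponents were obtained in \cite{ZZ}. Local versions, with hypotheses on a single ball, are due to Guo-Song \cite{GS}, to Vu \cite{Vu} and, in big cohomology classes, to Do-Nguyen-Vu \cite{DNV}.

These estimates, like Ko{\l}odziej's $L^\infty$-estimate \cite{Kol}, compare the volume form with that of a background K\"ahler manifold $(X,\omega)$. They rest on the uniform version of Skoda's theorem \cite{Sko,Tian,Zer}: there are $\alpha,C>0$ such that
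\begin{equation}\label{eq-skoda}
\int_X e^{\alpha(\sup_X\varphi-\varphi)}\,\omega^n\le C\int_X\omega^n\qquad\text{for every $\omega$-psh function }\varphi .
\end{equation}
The classical proof takes place in holomorphic charts. Its constants are therefore lost when the complex structure degenerates or the background collapses, which is what usually happens in questions about Gromov-Hausdorff convergence. Uniform constants are known for some special families. Di Nezza-Guedj-Guenancia \cite{DGG} treated one-parameter families with irreducible fibers, and Li \cite{Li} treated polarized algebraic degenerations of Calabi-Yau manifolds by means of semistable models. Polarized non-collapsed manifolds with a lower Ricci bound have controlled projective embeddings \cite{DonSun,LS}, and uniform estimates for Monge-Amp\`ere equations were derived from these in \cite{GKSS}.

It is natural to ask whether the constants in \eqref{eq-skoda} are controlled by the data of Gromov's precompactness theorem alone. Riemannian methods only use the inequality $\Delta\varphi\ge -n$, and they give a bound in $L^q$ for $q<n/(n-1)$. We show that the answer is nevertheless yes. To our knowledge this is new even for Ricci-flat metrics.

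We first fix the notation. Put $d^c:=i(\bar\partial-\partial)$ and $\omega_u:=\omega+dd^cu$. With this normalization $\Delta u=\tr_\omega dd^cu$ is the Riemannian Laplacian, $du\wedge d^cu\le|\nabla u|^2\omega$, and $\Ric(\omega)=-\frac12dd^c\log\omega^n$. For $K\ge0$ and $D>0$, let $\cR(n,K,D)$ be the class of compact connected K\"ahler manifolds $(X,\omega)$ of dimension $n$ with
\[\Ric(\omega)\ge-K\omega\qquad\text{and}\qquad\diam(X,\omega)\le D.\]
Write $V:=\int_X\omega^n$ and $\mu:=V^{-1}\omega^n$. The mass of a closed positive $(1,1)$-current $T$ and the Monge-Amp\`ere energy of a bounded $\omega$-psh function $\varphi$ are
\[\|T\|:=\frac1V\int_XT\wedge\omega^{n-1},\qquad E(\varphi):=\frac1{(n+1)V}\sum_{j=0}^n\int_X\varphi\,\omega_\varphi^j\wedge\omega^{n-j}.\]

\begin{theorem}\label{thm-global}
Let $(X,\omega)\in\cR(n,K,D)$ and put $\Gamma:=5D^2e^{3KD^2}$. Let $s\ge0$ and $A>0$.
\begin{itemize}
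\item[(i)] For every $\omega$-psh function $\varphi$,
\[\mu\big(\varphi\le\sup\nolimits_X\varphi-s\big)\le\exp\Big(1-\frac{s}{(n+1)\Gamma}\Big).\]
\item[(ii)] For every bounded $\omega$-psh function $\varphi$,
\[\mu\big(\varphi\le E(\varphi)-s\big)\le e^{-s/\Gamma}.\]
\item[(iii)] Let $h\in L^1(X)$ satisfy $\int_Xh\,d\mu=0$ and $dd^ch=T_1-T_2$, where $T_1,T_2$ are closed positive currents of mass at most $A$. Then
\[\mu\big(|h|\ge s\big)\le2\exp\Big(1-\frac{s}{n(n+1)A\Gamma}\Big).\]
\item[(iv)] Let $h\in W^{1,2}(X)$ satisfy $\int_Xh\,d\mu=0$ and $dh\wedge d^ch\le T$, where $T$ is a closed positive current of mass at most $A$. Then
\[\mu\big(|h|\ge s\big)\le2\exp\Big(-\frac{s^2}{n(n+1)A\Gamma}\Big).\]
\end{itemize}
\end{theorem}

Part (i) gives \eqref{eq-skoda} with $\alpha^{-1}=2(n+1)\Gamma$ and $C=1+e$. It is a lower bound for Tian's $\alpha$-invariant in Riemannian terms. For example, if $\omega\in2\pi c_1(L)$, then a non-zero section of $L^k$ vanishes to order at most $2n(n+1)\Gamma k$ at every point. Part (ii) is a Moser-Trudinger inequality whose constant does not depend on the dimension. It is known that a \emph{positive} lower Ricci bound gives a lower bound for the Moser-Trudinger exponent, that is, for the analytic $\delta$-invariant \cite{Bern,BBJ,Zhang}. That fact is the analogue of Lichnerowicz's eigenvalue estimate, and (ii) is the analogue of the estimate of Li-Yau \cite{LY80}. Parts (iii) and (iv) are uniform versions of the exponential estimates for dsh functions \cite{DS1} and for the complex Sobolev space \cite{DS2,DMV}. When $K=0$, the scale $D^2$ is optimal on every manifold of diameter $D$, up to a dimensional factor (Remark~\ref{rem-sharp}).

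Our second result holds at every scale and needs no diameter bound.

\begin{theorem}\label{thm-local}
There are constants $\alpha,C>0$, depending only on $n$, with the following property. Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n$ with $\Ric(\omega)\ge-R^{-2}\omega$, and let $B=B(o,r)$ be a geodesic ball with $r\le R$. Let $\varphi$ be $\omega$-psh, and let $N\ge r^2$ be such that
\[\varphi\le\sup_B\varphi+\frac Nr\min\big(d(o,\cdot),R\big)\quad\text{on }X.\]
Then
\[\int_B\exp\Big(\frac{\alpha}{N}\big(\sup_B\varphi-\varphi\big)\Big)\,\omega^n\le C\int_B\omega^n .\]
In particular, the Lelong number of $\varphi$ at $o$ is at most $2nN/\alpha$.
\end{theorem}

For $r=R$ one can take $N=r^2+\sup_X\varphi-\sup_B\varphi$. The theorem applies, for instance, to all K\"ahler-Einstein metrics of negative curvature on compact manifolds, whatever their volume and diameter.

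We now return to non-collapsing, in the setting of \cite{DNV}. Let $T$ be a closed positive $(1,1)$-current which is a smooth K\"ahler form on a non-empty open set $U_T\subset X$. Let $V_T:=\int_X\langle T^n\rangle$ be its non-pluripolar volume. We write $B_T$ and $\vol_T$ for the balls and the volume form $T^n$ of the metric $T$ on $U_T$. We write $d_T(x,\partial U_T)$ for the supremum of the radii of the balls centered at $x$ which are relatively compact in $U_T$.

\begin{theorem}\label{thm-noncollapse}
Let $(X,\omega)\in\cR(n,K,D)$ and $p>n$. Let $T$ be as above, with $\|T\|\le A$. Let $x_0\in U_T$ and $0<R_0\le d_T(x_0,\partial U_T)$, and assume that
\begin{equation}\label{eq-entropy}
\int_{B_T(x_0,R_0)}f\log^p(e+f)\,d\mu\le M,\qquad\text{where }V_T^{-1}T^n=f\mu\text{ on }U_T.
\end{equation}
Then there is a constant $c=c(n,K,D,A,M,p)>0$ such that
\[\vol_T\big(B_T(x_0,r)\big)\ge c\,r^{\frac{2np}{p-n}}\,V_T\qquad\text{for }0<r\le\min(R_0,1).\]
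\end{theorem}

The main point is that $c$ does not depend on the manifold. The statement also strengthens \cite[Theorem 1.1]{DNV} on a fixed manifold, since that theorem assumes a global bound on the potential of $T$ and has an exponent larger than $4n^2$.

\begin{corollary}\label{cor-main}
Let $(X,\omega)$ range over $\cR(n,K,D)$.
\begin{itemize}
\item[(i)] Fix $A,M$ and $p>n$. Consider the K\"ahler metrics $T$ on $X$ with $\|T\|\le A$ and $\int_Xf\log^p(e+f)\,d\mu\le M$. The metric spaces $(X,d_T)$ have uniformly bounded diameter and form a precompact set for the Gromov-Hausdorff topology.
\item[(ii)] Let $\theta\le A\omega$ be a smooth closed form in a big class, and let $V_\theta$ be the largest non-positive $\theta$-psh function. Let $\varphi$ be $\theta$-psh with $\sup_X\varphi=0$ and $\langle(\theta+dd^c\varphi)^n\rangle=\vol(\{\theta\})f\mu$, where $f$ is a probability density with $\|f\|_{L^p(\mu)}\le M$ for some $p>1$. Then $\varphi\ge V_\theta-C(n,K,D,A,M,p)$.
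\end{itemize}
\end{corollary}

Let us describe the proof. Theorem~\ref{thm-global} reduces to the following assertion: if $\omega_u^n\le e^H\omega^n$, then the oscillation of $u$ grows at most linearly in $H$. To prove it, we join $0$ to $u$ by a weak geodesic, and we apply to this geodesic the solution operator $\cP$ of an Aubin-Yau equation. Under a lower Ricci bound, $\cP$ sends subgeodesics to subgeodesics, by the positivity theorem of Schumacher and P\u{a}un \cite{Sch,Paun}. The linearization of $\cP$ at $0$ is a resolvent of the Laplacian of $\omega$. Convexity then bounds $\cP(u)$ from below by a heat kernel average of the initial speed of the geodesic. On the other hand, the maximum principle bounds $\cP(u)$ from above in terms of $u$ and $H$.

The idea of differentiating a convex quantity at the start of a geodesic comes from Berman-Berndtsson \cite{BB}, who applied it to Bergman kernels to prove Moser-Trudinger inequalities. With $\cP$ in place of the Bergman kernel, the derivative is a Riemannian object and no line bundle is needed. For Theorem~\ref{thm-local} we localize the argument by mixed energy estimates of the kind introduced in \cite{Vu,DNV}. Our functions are always defined on the whole compact manifold. We do not treat psh functions given only on a ball.

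Section~\ref{sec-reg} contains the key inequality for $\cP$, and Section~\ref{sec-osc} the oscillation estimate. The energy estimates are proved in Section~\ref{sec-energy} and applied to balls in Section~\ref{sec-ball}. The main results are proved in Section~\ref{sec-proofs}.

\section{Regularization of quasi-plurisubharmonic functions}\label{sec-reg}

In this section $(X,\omega)$ is a compact connected K\"ahler manifold with $\Ric(\omega)\ge-K\omega$, where $K\ge0$. We use freely the Bedford-Taylor calculus of bounded $\omega$-psh functions, for which we refer to \cite{GZ}. This includes integration by parts, locality in the plurifine topology, the domination principle, and the comparison principle $\int_{\{u<v\}}\omega_v^n\le\int_{\{u<v\}}\omega_u^n$.

For $\lambda>0$ and a bounded Borel function $F$, the equation
\begin{equation}\label{eq-AY}
\omega_\psi^n=e^{\lambda\psi+F}\omega^n
\end{equation}
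has a unique bounded $\omega$-psh solution \cite{Kol,EGZ}. By the comparison principle, this solution lies below every bounded $\omega$-psh function $w$ with $\omega_w^n\le e^{\lambda w+F}\omega^n$. If $F$ is smooth, then $\psi$ is smooth and $\omega_\psi>0$ \cite{Aubin,Yau}. In that case $\psi$ depends smoothly on parameters, by the implicit function theorem.

Fix $\beta>0$ and put $\lambda:=\beta+2K$. For a bounded $\omega$-psh function $v$, let $\cP(v)$ be the solution of
\begin{equation}\label{eq-P}
\omega_\psi^n=e^{\lambda\psi-\beta v}\omega^n .
\end{equation}
Apart from the term $2K$, this is the regularization used by Berman in \cite{Berman}. The operator $\cP$ is increasing, and $\cP(c)=\beta c/\lambda$ for a constant $c$. If $v_j$ decreases to a bounded function $v$, then $\cP(v_j)$ decreases to a bounded solution of \eqref{eq-P}, hence to $\cP(v)$. Moreover,
\begin{equation}\label{eq-sub}
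\Delta\cP(v)\ge\lambda\cP(v)-\beta v
\end{equation}
in the sense of distributions. For smooth $v$ this follows from $x-1\ge\log x$, applied to the eigenvalues of $\omega_{\cP(v)}$. The general case follows by decreasing approximation.

Next we recall weak geodesics. Let $\Sigma:=\{\zeta\in\mathbb C:0<\operatorname{Re}\zeta<1\}$. A family $(u_t)_{0<t<1}$ is a \emph{subgeodesic} if $(x,\zeta)\mapsto u_{\operatorname{Re}\zeta}(x)$ is $\omega$-psh on $X\times\Sigma$, where $\omega$ also denotes its pull-back. In that case $u_t(x)$ is convex in $t$.

Let $u\ge0$ be bounded and $\omega$-psh. The \emph{geodesic} $(u_t)$ from $0$ to $u$ is the largest subgeodesic with $\limsup_{t\to0}u_t\le0$ and $\limsup_{t\to1}u_t\le u$. It attains these boundary values uniformly and satisfies $E(u_t)=tE(u)$; see \cite[Section 2.2]{Bern} and \cite[Chapter 3]{Darvas}. Since $0$ is a competitor, $0\le u_t\le tu$. Hence the initial speed
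\[g_u:=\lim_{t\to0^+}u_t/t\]
exists at every point, and $0\le g_u\le u$. The inequality $E(u_t)\le\int_Xu_t\,d\mu$ gives
\begin{equation}\label{eq-speed}
E(u)\le\int_Xg_u\,d\mu .
\end{equation}

Let $G_\lambda:=(\lambda-\Delta)^{-1}$. This operator preserves positivity and maps bounded functions to continuous ones. By \eqref{eq-sub} we have $\cP(u)\le\beta G_\lambda u$. The main result of this section is a linear bound in the opposite direction.

\begin{theorem}\label{thm-key}
For every bounded $\omega$-psh function $u\ge0$ we have $\beta G_\lambda g_u\le\cP(u)$. If in addition $\omega_u^n\le e^H\omega^n$ for a constant $H$, then
\begin{equation}\label{eq-key}
\beta\lambda\,G_\lambda g_u\le\lambda u+H\qquad\text{on }X.
\end{equation}
\end{theorem}

The Ricci curvature enters through the following lemma. It is a special case of the results of \cite{Sch,Paun}, and we include the short proof.

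\begin{lemma}\label{lem-positivity}
Let $\Phi$ be a bounded $\omega$-psh function on $X\times\Sigma$, and put $\Psi(\cdot,\zeta):=\cP(\Phi(\cdot,\zeta))$. Then $\Psi$ is $\omega$-psh on $X\times\Sigma$.
\end{lemma}

\begin{proof}
The statement is local in $\zeta$. The bounded function $\Phi-|\zeta|^2$ is psh with respect to the K\"ahler form $\omega+dd^c|\zeta|^2$ over a disc in $\Sigma$. By \cite{BK}, over a smaller disc it is a decreasing limit of smooth functions with the same property. Since $\cP$ is continuous along decreasing sequences, we may assume that $\Phi$, and hence $\Psi$, is smooth.

Write locally $\omega=dd^c\rho$ and $U:=\rho+\Psi$. Latin indices refer to coordinates $z$ on $X$. The matrix $(U_{j\bar k})$ is positive definite, and \eqref{eq-P} reads
\[\lambda U-\log\det(U_{j\bar k})=\beta(\rho+\Phi)+\big(2K\rho-\log\det(\rho_{j\bar k})\big).\]
The right-hand side is psh in $(z,\zeta)$, by the assumptions on $\Phi$ and on $\Ric(\omega)$. The function
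\[c:=U_{\zeta\bar\zeta}-U^{j\bar k}U_{\zeta\bar k}U_{j\bar\zeta}\]
is globally defined, and $U$ is psh if and only if $c\ge0$.

Fix $\zeta$, and consider a minimum point of $c(\cdot,\zeta)$ on $X$. A change of coordinates $z\mapsto az+b\zeta$, with $a\in GL_n(\mathbb C)$ and $b\in\mathbb C^n$, preserves $c$ and changes $\log\det(U_{j\bar k})$ by a constant. So we may assume that $U_{j\bar k}=\delta_{jk}$ and $U_{\zeta\bar k}=0$ at this point. There we obtain
\begin{align*}
0\le\sum_jc_{j\bar j}&=\sum_jU_{\zeta\bar\zeta j\bar j}-\sum_{j,k}|U_{\zeta j\bar k}|^2-\sum_{j,k}|U_{\zeta\bar j\bar k}|^2\\
&\le\big(\log\det(U_{j\bar k})\big)_{\zeta\bar\zeta}\le\lambda U_{\zeta\bar\zeta}=\lambda c .
\end{align*}
Thus $c\ge0$ everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-key}]
Let $(u_t)$ be the geodesic from $0$ to $u$, and put $\psi_t:=\cP(u_t)$. By monotonicity, $0\le\psi_t\le t\sup_Xu$ and $\psi_t\le\cP(u)$. By Lemma~\ref{lem-positivity}, $\psi_t$ is convex in $t$. Therefore $\psi_t/t$ decreases, as $t\to0$, to a bounded function $\dot\psi$, and
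\[\dot\psi\le\lim_{t\to1}\psi_t/t\le\cP(u).\]

We now identify $\dot\psi$. The function $F_t:=\lambda\psi_t-\beta u_t$ is $O(t)$ uniformly on $X$, and $\int_Xe^{F_t}d\mu=1$ by \eqref{eq-P}. Hence $\int_XF_t\,d\mu=O(t^2)$. By \eqref{eq-sub}, the distribution $\Delta\psi_t-F_t$ is then a positive measure of mass $O(t^2)$. Dividing by $t$ and letting $t\to0$, we get $\Delta\dot\psi=\lambda\dot\psi-\beta g_u$.

It follows that $\beta G_\lambda g_u=\dot\psi\le\cP(u)$ almost everywhere. Since $G_\lambda g_u$ is continuous and $\cP(u)$ is upper semi-continuous, $\beta G_\lambda g_u\le\cP(u)$ everywhere.

Finally, assume that $\omega_u^n\le e^H\omega^n$ and put $w:=u+H/\lambda$. Since $\lambda\ge\beta$ and $u\ge0$, we have $\omega_w^n\le e^{\lambda w-\beta u}\omega^n$. Thus $\cP(u)\le w$, which gives \eqref{eq-key}.
\end{proof}

\section{Oscillation estimate}\label{sec-osc}

We now combine Theorem~\ref{thm-key} with a lower bound for the heat kernel.

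\begin{theorem}\label{thm-osc}
Let $(X,\omega)\in\cR(n,K,D)$ and $\Gamma=5D^2e^{3KD^2}$. Let $u$ be a bounded $\omega$-psh function with $\inf_Xu=0$ and $\omega_u^n\le e^H\omega^n$. Then
\[E(u)\le\Gamma H,\qquad\int_Xu\,d\mu\le(n+1)\Gamma H,\qquad\sup_Xu\le(n+1)\Gamma(1+H).\]
\end{theorem}

Let $P_\tau:=e^{\tau\Delta}$, and let $k_\tau(x,y)$ be its kernel with respect to $\mu$. Then $G_\lambda=\int_0^\infty e^{-\lambda\tau}P_\tau\,d\tau$. Every $\omega$-psh function $\varphi$ satisfies $\Delta\varphi\ge-n$, and hence
\begin{equation}\label{eq-heat}
P_\tau\varphi\ge\varphi-n\tau .
\end{equation}
We use Wang's logarithmic Harnack inequality (\cite{Wang}, see also \cite[Section 5.6]{BGL}). It states that, for positive functions $f$,
\[P_\tau(\log f)(x)\le\log P_\tau f(y)+\frac{K\,d(x,y)^2}{2(1-e^{-2K\tau})},\]
where the last term is $d(x,y)^2/4\tau$ if $K=0$. Take $f=k_\tau(x,\cdot)$. The left-hand side is then non-negative by Jensen's inequality, and $P_\tau f(y)=k_{2\tau}(x,y)$. Since $a/(1-e^{-a})\le1+a$ for $a>0$, we obtain
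\begin{equation}\label{eq-kernel}
k_\tau(x,y)\ge\exp\Big(-\frac{1+KD^2}{2}\Big)\qquad\text{for all }x,y\in X\text{ and }\tau\ge D^2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm-osc}]
Take $\beta=D^{-2}$, so that $\lambda D^2=1+2KD^2$. Since $g_u\ge0$, \eqref{eq-kernel} and \eqref{eq-speed} give
\[\beta\lambda\,G_\lambda g_u\ge\beta\lambda\int_{D^2}^\infty e^{-\lambda\tau}P_\tau g_u\,d\tau\ge D^{-2}e^{-\frac32-\frac52KD^2}\int_Xg_u\,d\mu\ge\Gamma^{-1}E(u).\]
By \eqref{eq-key}, $\Gamma^{-1}E(u)\le\lambda u(x)+H$ for every $x$. Taking the infimum over $x$ proves the first inequality. As $u\ge0$, all terms in the definition of $E(u)$ are non-negative. So $\int_Xu\,d\mu\le(n+1)E(u)$, which proves the second.

For the third, apply \eqref{eq-heat} with $\tau=D^2$ at a maximum point of $u$. Together with \eqref{eq-kernel}, this gives $\int_X(\sup_Xu-u)\,d\mu\le n\Gamma$. It remains to add the second inequality.
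\end{proof}

\section{Energy estimates}\label{sec-energy}

The two estimates in this section say that a potential of size $L$ moves Monge-Amp\`ere mass over distances of order $\sqrt L$ at most. They are variants of the mixed energy estimates of \cite[Section 2.3]{Vu} and \cite[Section 5]{DNV}. Only first derivatives of the weights appear, so no curvature assumption is needed. We fix a point $o\in X$ and put $\delta:=d(o,\cdot)$.

\begin{proposition}\label{prop-energy1}
Let $u$ be $\omega$-psh with $\sup_Xu-\inf_Xu\le L$. Then, for every $t>0$,
\[\int_{B(o,t)}\omega_u^n\le C(n)\int_{B(o,t+2\sqrt L)}\omega^n .\]
\end{proposition}

\begin{proposition}\label{prop-energy2}
Let $v$ and $\psi$ be bounded $\omega$-psh functions such that $\omega_v\ge\omega/2$ and $w:=\max(v-\psi,0)\le L$. Put $\eta:=e^{-\delta/\sqrt L}$. Then
\[\int_X\eta w\,\omega^n\le4^n\int_X\eta w\,\omega_\psi^n .\]
\end{proposition}

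\begin{proof}[Proof of Proposition~\ref{prop-energy1}]
We may assume that $0\le u\le L$. Choose a smooth function $0\le\chi\le1$ which equals $1$ on $B(o,t)$, has support in $B(o,t+2\sqrt L)$, and satisfies $|\nabla\chi|^2\le1/L$. Put
\[J_k:=\int_{\{\chi>0\}}\chi^{2k}e^{u/L}\,\omega_u^k\wedge\omega^{n-k}.\]
Let $k\ge1$ and $Q:=\omega_u^{k-1}\wedge\omega^{n-k}$. Integration by parts and the Cauchy-Schwarz inequality give
\begin{align*}
\int_X\chi^{2k}e^{u/L}dd^cu\wedge Q&=-\int_Xe^{u/L}\big(L^{-1}\chi^{2k}du\wedge d^cu+2k\chi^{2k-1}d\chi\wedge d^cu\big)\wedge Q\\
&\le k^2L\int_Xe^{u/L}\chi^{2k-2}d\chi\wedge d^c\chi\wedge Q\le k^2J_{k-1}.
\end{align*}
Hence $J_k\le(1+k^2)J_{k-1}$, and the result follows by induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-energy2}]
The function $\delta$ is a uniform limit of smooth functions with gradient at most $1$. So we may assume that $\eta$ is smooth and that $d\eta\wedge d^c\eta\le L^{-1}\eta^2\omega$. Put
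\[I_j:=\int_X\eta w\,\omega_\psi^j\wedge\omega_v^{n-j},\qquad Q:=\omega_\psi^j\wedge\omega_v^{n-1-j}\quad(j<n).\]
The function $w=\max(v,\psi)-\psi$ is a difference of bounded $\omega$-psh functions, and it equals $v-\psi$ on the plurifine open set $\{w>0\}$. Therefore
\begin{align*}
I_{j+1}-I_j&=-\int_X\eta w\,dd^cw\wedge Q=\int_X\big(\eta\,dw\wedge d^cw+w\,d\eta\wedge d^cw\big)\wedge Q\\
&\ge-\frac14\int_X\frac{w^2}{\eta}\,d\eta\wedge d^c\eta\wedge Q\ge-\frac14\int_X\eta w\,\omega\wedge Q\ge-\frac12I_j .
\end{align*}
Thus $I_0\le2^nI_n$. We conclude by using $\omega^n\le2^n\omega_v^n$.
\end{proof}

\section{Sublevel sets in geodesic balls}\label{sec-ball}

In this section we prove the two ingredients of Theorem~\ref{thm-local}. We put $B:=B(o,1)$, $\delta:=d(o,\cdot)$ and $\varepsilon:=1/(4n)$. The letters $c,C$ denote positive constants which depend only on $n$.

We need two classical facts. First, if $\Ric(\omega)\ge-\varepsilon^2\rho^{-2}\omega$ for some $\rho>0$, then the Bishop-Gromov inequality gives
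\begin{equation}\label{eq-BG}
\mu(B(o,t))\le t^{2n}e^{t/(2\rho)}\mu(B)\qquad\text{for }t\ge1 .
\end{equation}
Second, if $\Ric(\omega)\ge-\omega$, then the Gaussian bounds of Li-Yau \cite{LY86} (see also \cite{SC}) give, for $x\in B$ and $1\le\tau\le2$,
\begin{equation}\label{eq-LY}
k_\tau(x,y)\ge\frac{c(n,t)}{\mu(B)}\quad\text{for }y\in B(o,t),\qquad\text{and}\qquad P_1\delta(x)\le C .
\end{equation}

\begin{theorem}\label{thm-ball}
Assume that $\Ric(\omega)\ge-\varepsilon^2\omega$. Let $\varphi\le0$ be an $\omega$-psh function with $\int_B|\varphi|\,d\mu\le\mu(B)$. Then
\[\mu\big(B\cap\{\varphi\le-s\}\big)\le Ce^{-cs}\mu(B)\qquad\text{for all }s\ge0.\]
\end{theorem}

We construct a potential $u$ whose Monge-Amp\`ere density is large only on the sublevel set. Theorem~\ref{thm-key} bounds the average of $g_u$ near $o$ from above. The function $\varphi$, on the other hand, forces $g_u\ge s/4$ on a set of definite volume near $o$.

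\begin{proof}
We may assume that $s\ge4$ and that $S:=B\cap\{\varphi\le-s\}$ has measure $e^{-H}\mu(B)>0$. Replacing $\varphi$ by $\max(\varphi,-s)$, we may also assume that $-s\le\varphi\le0$, with $\varphi=-s$ on $S$.

\smallskip
\noindent\emph{Step 1: the auxiliary potential.} Put $m:=n+1$. For $a\ge e^{-m}$, let $u^a$ be the bounded $\omega$-psh solution of
\[\omega_u^n=e^{u/s}\big(a\one_S+e^{-m}\one_{X\setminus S}\big)\omega^n,\]
which is an equation of the form \eqref{eq-AY}. We have $u^a=ms$ for $a=e^{-m}$. By comparison, $u^a-s\log(a'/a)\le u^{a'}\le u^a$ for $a\le a'$. Since $a\int_Se^{u^a/s}d\mu\le1$, the infimum of $u^a$ tends to $-\infty$ as $a\to\infty$. So we can choose $a$ such that $u:=u^a$ has infimum $0$. Then
\[0\le u\le ms\qquad\text{and}\qquad\omega_u^n\le e^ma\,\omega^n.\]
By Proposition~\ref{prop-energy1} and \eqref{eq-BG},
\[a\,\mu(S)\le V^{-1}\int_B\omega_u^n\le C\mu\big(B(o,1+2\sqrt{ms})\big)\le e^{C\sqrt s}\mu(B).\]
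Therefore
\begin{equation}\label{eq-density}
\omega_u^n\le e^{H+C\sqrt s}\,\omega^n .
\end{equation}

Let $\ell\le s/2$ be a bounded $\omega$-psh function with $\omega_\ell\ge\omega/2$ and $\ell\le u$ on $S$. We claim that $\ell\le u$ on $X$. Indeed, the set $\{u<\ell\}$ does not meet $S$, so the comparison principle gives
\[2^{-n}\int_{\{u<\ell\}}\omega^n\le\int_{\{u<\ell\}}\omega_u^n\le e^{\frac12-m}\int_{\{u<\ell\}}\omega^n .\]
Since $e^{\frac12-m}<2^{-n}$, we get $\ell\le u$ almost everywhere, hence everywhere.

Taking $\ell=(\varphi+s)/2$, we obtain
\begin{equation}\label{eq-lower}
u\ge(\varphi+s)/2 .
\end{equation}
Moreover, there is a point $x\in S$ with $u(x)<1$. Otherwise the claim with $\ell=1$ would contradict $\inf_Xu=0$.

\smallskip
\noindent\emph{Step 2: upper bound for the speed.} Apply \eqref{eq-key} at $x$, with $\beta=1$ and $K=\varepsilon^2$. By \eqref{eq-density} we get $G_\lambda g_u(x)\le C(H+\sqrt s)$. Since $g_u\ge0$, \eqref{eq-LY} yields
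\begin{equation}\label{eq-upper}
\int_{B(o,t)}g_u\,d\mu\le C(n,t)\,(H+\sqrt s)\,\mu(B)\qquad\text{for every }t\ge1 .
\end{equation}

\smallskip
\noindent\emph{Step 3: lower bound for the speed.} Let $\psi$ be the largest $\omega$-psh function below $\min(0,\varphi/2+s/4)$, and put $Z:=\{\psi=0\}$. We have $\varphi/2\le\psi\le0$. By \eqref{eq-lower}, the subgeodesic $\psi+ts/4$ is a competitor for the geodesic from $0$ to $u$. Hence
\begin{equation}\label{eq-contact}
g_u\ge s/4\qquad\text{on }Z.
\end{equation}
This is the easy half of the known relation between initial speeds and contact sets; see \cite{RWN,Darvas}. By \cite[Lemma 3.7]{DDL},
\[\omega_\psi^n\le\one_Z\,\omega^n+\one_{\{\psi=\varphi/2+s/4\}}\,\omega_{\varphi/2}^n .\]

Put $v:=\varphi/2+1$ and $w:=\max(v-\psi,0)$. Then $1+\varphi/2\le w\le1$, so $\int_Bw\,d\mu\ge\mu(B)/2$. Since $s\ge4$, the function $w$ vanishes where $\psi=\varphi/2+s/4$. Proposition~\ref{prop-energy2} with $L=1$ now gives
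\[\frac{\mu(B)}{2e}\le\int_Xe^{-\delta}w\,d\mu\le4^n\int_Ze^{-\delta}d\mu .\]
By \eqref{eq-BG} with $\rho=1$, for every integer $t\ge1$ we have
\[\int_{\{\delta\ge t\}}e^{-\delta}d\mu\le\mu(B)\sum_{j\ge t}(j+1)^{2n}e^{(1-j)/2}.\]
So there is $t=t(n)$ such that $\mu(Z\cap B(o,t))\ge c\,\mu(B)$.

Comparing \eqref{eq-upper} with \eqref{eq-contact}, we obtain $s\le C(H+\sqrt s)$. Thus $H\ge cs-C$, which is the assertion.
\end{proof}

The second ingredient allows us to treat functions of linear growth. A lower Ricci bound does not control the complex Hessian of $\delta$, and the following function serves as a substitute for $-\delta$.

\begin{lemma}\label{lem-peak}
Assume that $\Ric(\omega)\ge-R^{-2}\omega$ with $R\ge1$. Then there is an $\omega$-psh function $b\le0$ such that
\[\int_B|b|\,d\mu\le C\mu(B)\qquad\text{and}\qquad b\le1-c\min(\delta,R).\]
\end{lemma}

\begin{proof}
Call an integer $k\ge0$ admissible if $2^k\le\varepsilon R$. For such $k$ put $t_k:=q(k+1)2^k$, where $q=q(n)$ is a large integer. Let $b_k$ be the largest $\omega$-psh function which is at most $0$ on $X$ and at most $-4^k$ on the open set $\{\delta>t_k\}$. Then $-4^k\le b_k\le0$. By balayage, $\omega_{b_k}^n$ vanishes on the open set $\{b_k<0\}\cap\{\delta<t_k\}$.

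Apply Proposition~\ref{prop-energy2} with $v=0$, $\psi=b_k$ and $L=4^k$. Then use Proposition~\ref{prop-energy1}, and \eqref{eq-BG} with $\rho=2^k$. This gives
\begin{align*}
\int_B|b_k|\,d\mu&\le C4^kV^{-1}\int_{\{\delta\ge t_k\}}e^{-\delta/2^k}\omega_{b_k}^n\le C4^k\sum_{j\ge q(k+1)}e^{-j}\mu\big(B(o,(j+3)2^k)\big)\\
&\le C2^{(2n+2)k}\mu(B)\sum_{j\ge q(k+1)}(j+3)^{2n}e^{-j/2}\le C\mu(B),
\end{align*}
provided that $q$ is large enough.

Put $b:=\frac14\sum_k2^{-k/2}b_k$, where the sum runs over the admissible $k$. The coefficients add up to less than $1$. So $b$ is $\omega$-psh and satisfies the first inequality.

For the second, fix a point and let $k$ be the largest admissible index with $\delta>t_k$ at this point. There $b\le-\frac14 2^{3k/2}$. Moreover, either $\delta\le t_{k+1}$ or $R<2^{k+1}/\varepsilon$, and in both cases $\min(\delta,R)\le C2^{3k/2}$. If there is no such $k$, then $\min(\delta,R)\le C$ and we use $b\le0$.
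\end{proof}

\section{Proof of main results}\label{sec-proofs}

\begin{proof}[Proof of Theorem~\ref{thm-global}]
Let $S$ be a Borel set with $\mu(S)=e^{-H}>0$. By \cite{Kol} there is a bounded $\omega$-psh function $u$ with $\omega_u^n=e^H\one_S\,\omega^n$ and $\inf_Xu=0$. Theorem~\ref{thm-osc} applies to it.

\smallskip
(i) Take $S=\{\varphi\le\sup_X\varphi-s\}$. The inequality $\varphi-\sup_X\varphi+s\le u$ holds on $S$, hence on $X$ by the domination principle. So $s\le\sup_Xu\le(n+1)\Gamma(1+H)$, which is (i).

\smallskip
(ii) Take $S=\{\varphi\le E(\varphi)-s\}$. In the same way, $\varphi-E(\varphi)+s\le u$ on $X$. Since $E$ is increasing, $s\le E(u)\le\Gamma H$, which is (ii).

\smallskip
(iii) and (iv). Take $S=\{h\ge s\}$ and $f:=e^HP_\tau\one_S$. This is a smooth positive probability density with $f\le e^H$. Let now $u$ be the smooth solution of $\omega_u^n=f\omega^n$ with $\inf_Xu=0$, and put $Q:=\sum_{j=0}^{n-1}\omega_u^j\wedge\omega^{n-1-j}$. Then $(f-1)\omega^n=dd^cu\wedge Q$. Also $\int_XT\wedge Q=nV\|T\|$ for every closed positive $(1,1)$-current $T$.

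In case (iii), Theorem~\ref{thm-osc} gives
\[\int_Xh(f-1)\,d\mu=\frac1V\int_Xu\,(T_1-T_2)\wedge Q\le nA\sup_Xu\le n(n+1)A\Gamma(1+H).\]
In case (iv), the Cauchy-Schwarz inequality gives
\begin{equation}\label{eq-CS}
\Big(\int_Xh(f-1)\,d\mu\Big)^2=\Big(\frac1V\int_Xdh\wedge d^cu\wedge Q\Big)^2\le nA\int_Xu(1-f)\,d\mu ,
\end{equation}
and the right-hand side is at most $n(n+1)A\Gamma H$ by Theorem~\ref{thm-osc}. As $\tau\to0$, the integral $\int_Xh(f-1)\,d\mu$ tends to the mean of $h$ on $S$, which is at least $s$. This bounds $\mu(h\ge s)$ in both cases. The same argument applies to $-h$.
\end{proof}

\begin{remark}\label{rem-sharp}
Suppose that $K=0$ and that $x,y\in X$ satisfy $d(x,y)=D=\diam(X,\omega)$. Apply \eqref{eq-CS} with $h=d(x,\cdot)$, $A=1$, $S=B(x,4^{-n-1}D)$ and $\tau$ small. The Bishop-Gromov inequality gives $f\le C(n)$ and $\mu(B(y,D/2))\ge4^{-n}$, so that $\int_Xh\,d\mu\ge4^{-n}D/2$. We obtain
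\[c(n)D^2\le\int_Xu(1-f)\,d\mu\le C(n)\int_X\big(\sup\nolimits_Xu-u\big)\,d\mu .\]
By Jensen's inequality, \eqref{eq-skoda} can only hold if $\alpha\le C(n)D^{-2}\log C$. Thus, when $\Ric(\omega)\ge0$, the best exponent in \eqref{eq-skoda} with $C=1+e$ is comparable to $D^{-2}$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm-local}]
After rescaling we have $r=1$, and we use the notation of Section~\ref{sec-ball}. Since $N\ge1$, we may replace $\varphi$ by the $\omega$-psh function $(\varphi-\sup_B\varphi)/N$. Then $\sup_B\varphi=0$ and $\varphi\le\min(\delta,R)$.

If $\psi\le\delta$ is any $\omega$-psh function, then \eqref{eq-heat} and \eqref{eq-LY} give $P_1(\delta-\psi)\le C-\psi$ on $B$. By the lower bound in \eqref{eq-LY}, it follows that
\begin{equation}\label{eq-L1}
\int_{B(o,2)}|\psi|\,d\mu\le C\big(1+|\sup_B\psi|\big)\mu(B).
\end{equation}
In particular $\int_B|\varphi|\,d\mu\le C\mu(B)$. Let $b$ and $c\le1$ be as in Lemma~\ref{lem-peak}, and put
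\[\psi:=\tfrac12(c\varphi+b-1).\]
This function is $\omega$-psh and non-positive, and $\int_B|\psi|\,d\mu\le C\mu(B)$. So $\sup_B\psi\ge-C$, and \eqref{eq-L1} bounds the mean of $|\psi|$ on $B(o,2)$.

By the Bishop-Gromov inequality, $B$ is covered by at most $C$ balls $B'$ of radius $\varepsilon$ centered in $B$, and their volumes are comparable to that of $B$. Hence there is $C_0=C_0(n)\ge1$ such that the mean of $|\psi|$ on each $B'$ is at most $C_0$. For the metric $\varepsilon^{-2}\omega$, each $B'$ is a unit ball and the Ricci curvature is at least $-\varepsilon^2$. Moreover, $\psi/C_0$ is psh with respect to this metric. Theorem~\ref{thm-ball} therefore gives
\[\mu\big(B\cap\{\psi\le-s\}\big)\le Ce^{-s/C}\mu(B)\qquad\text{for }s\ge0.\]
Since $\psi\le c\varphi/2$, the integral estimate follows. The bound on the Lelong number holds because $|z|^{-2n}$ is not integrable near $0\in\mathbb C^n$.
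\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-noncollapse}]
Here the constants depend only on $n,K,D,A,M,p$. As in \cite{GPSS,GS}, we use an auxiliary Monge-Amp\`ere equation. Put $\nu:=V_T^{-1}T^n$ on $U_T$ and $v(r):=\nu(B_T(x_0,r))\le1$. Fix $r\le\min(R_0,1)$, and write
\[B:=B_T(x_0,r),\qquad B':=B_T(x_0,r/2),\qquad v:=v(r),\qquad v':=v(r/2).\]

Since $V_T>0$, the class $\{T\}$ is big and $\vol(\{T\})\ge V_T$. By \cite[Theorems A and B]{BEGZ}, this class contains a positive current $T'=T+dd^ch$ with minimal singularities such that
\[\langle T'^n\rangle=\vol(\{T\})\,\frac{\one_{B'}\nu}{v'}\ge\frac{\one_{B'}T^n}{v'}.\]
On $U_T$ the function $h$ is $T$-psh and locally bounded, hence in $W^{1,2}_{\rm loc}$. The inequality for mixed Monge-Amp\`ere measures \cite{Dinew} gives
\begin{equation}\label{eq-laplace}
\Delta_Th\ge n\big(v'^{-1/n}\one_{B'}-1\big)\qquad\text{on }U_T.
\end{equation}

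Normalize $h$ by $\int_Xh\,d\mu=0$. By Theorem~\ref{thm-global}(iii), $\int_Xe^{\alpha|h|}d\mu\le C$ for a uniform $\alpha>0$. At every point of $B$, either $\alpha|h|\le2\log(e+f)$ or $f\le e^{\alpha|h|/2}$. Hence \eqref{eq-entropy} gives
\[\int_B|h|^p\,d\nu\le C_1\]
for a uniform $C_1\ge1$. Put $L:=(2C_1/v')^{1/p}\ge1$ and $W:=\max(h+2L,0)$. By Chebyshev's inequality, $W\ge L$ on a subset of $B'$ of measure at least $v'/2$. Since $C_1\le L^pv$, we also have $\int_BW^pd\nu\le CL^pv$. By H\"older's inequality, $\int_BW^{p-1}d\nu\le CL^{p-1}v$.

Let $0\le\chi\le1$ be a Lipschitz function with compact support in $B$, such that $\chi=1$ on $B'$ and $|\nabla\chi|_T\le4/r$. We test \eqref{eq-laplace} against $\chi^2W^{p-1}$. (If $p<2$, we use $(W+t)^{p-1}-t^{p-1}$ in place of $W^{p-1}$ and let $t\to0$.) By the Cauchy-Schwarz inequality,
\[n\int_B\chi^2W^{p-1}\big(v'^{-1/n}\one_{B'}-1\big)\,d\nu\le\frac1{p-1}\int_BW^p|\nabla\chi|_T^2\,d\nu .\]
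Thus $L^{p-1}v'^{\,1-1/n}\le C(r^{-2}L^p+L^{p-1})v\le Cr^{-2}L^pv$. With $\gamma:=\frac1n-\frac1p\in(0,1)$, this reads
\[v(r/2)^{1-\gamma}\le Cr^{-2}v(r).\]

In terms of $y(r):=r^{-2/\gamma}v(r)$ we have $y(r)\ge c\,y(r/2)^{1-\gamma}$, where we may take $c\le1$. By iteration,
\[y(r)\ge c^{1/\gamma}\,y(2^{-k}r)^{(1-\gamma)^k}\qquad\text{for every }k\ge1.\]
Since $T$ is smooth near $x_0$, we have $|\log y(2^{-k}r)|=O(k)$. So the last factor tends to $1$ as $k\to\infty$. This proves the theorem, because $2/\gamma=2np/(p-n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-main}]
(i) By Theorem~\ref{thm-noncollapse}, for $r\le1$ the space $(X,d_T)$ contains at most $c^{-1}r^{-2np/(p-n)}$ disjoint balls of radius $r$. Taking $r=1$ and centers along a minimizing geodesic bounds the diameter. Precompactness then follows from Gromov's criterion.

(ii) The estimate of \cite[Theorem 1.9]{DGG} bounds $V_\theta-\varphi$ in terms of $n$, $p$, $\|f\|_{L^p(\mu)}$ and two constants $\alpha,C$ such that $\int_Xe^{-\alpha\psi}d\mu\le C$ for all $\theta$-psh functions $\psi$ with $\sup_X\psi=0$. For such $\psi$, the function $\psi/A$ is $\omega$-psh. By Theorem~\ref{thm-global}(i), we may therefore take $\alpha^{-1}=2(n+1)A\Gamma$ and $C=1+e$.
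\end{proof}

\end{document}
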